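\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\def\F{{\mathbb F}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\E{{\mathbb E}}\def\e{{\mathbf e}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}\def\cR{{\mathcal R}}\def\cU{{\mathcal U}}\def\cZ{{\mathcal Z}}
\def\fB{{\mathfrak B}}\def\fF{{\mathfrak F}}

\begin{document}

\title{On the complexity of pseudo-random sets at consecutive points, and leakage resilience at polynomially small rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\textbf{Keywords:} pseudo-random subsets, complexity, secret sharing, Reed--Solomon codes, Gowers norms. \textbf{Classification:} 11K45, 11B30, 94A62.}}

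\begin{abstract}
Let $S_1,\ldots,S_n$ be arbitrary dense subsets of $\F_p$ and let $P$ be a random polynomial of degree less than $k$. How small may $k$ be if the events $P(i)\in S_i$ are to remain almost independent? Earlier results treat a fixed ratio $k/n$. We prove that $k\ge n^{1-c}$ suffices, with an absolute constant $c>0$, once $p$ is large in terms of $n$.

It follows that, for every $S$ which is dense together with its complement, the sets $\{x:f(x)\in S\}$ with $\deg f=d$ realise all patterns on any arithmetic progression of length $d^{1+c}$, even if $f$ is required to split. It also follows that Shamir's secret sharing scheme at the points $1,\ldots,n$ resists arbitrary local leakage of $c\log_2n$ bits per share at threshold about $n^{1-c}$. The exponent $1-c$ cannot be taken below $1/2$. The proof combines an $\ell$-adic counting argument with the inverse theorem for the Gowers norms.
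\end{abstract}

\section{Introduction}

A simple way to produce a random-looking subset of $\F_p$ is to fix $S\subset\F_p$, to choose a polynomial $f$, and to take
$$\cR(f,S)=\{x\in\F_p: f(x)\in S\}.$$
In applications one wants the behaviour of such a set at some places to leave its behaviour at other places undetermined. Ahlswede, Khachatrian, Mauduit and S\'ark\"ozy \cite{AKMS} introduced a measure of this property for binary sequences. For subsets it takes the following form \cite{DMS}.

\begin{definition}
A family $\cF$ of subsets of $\F_p$ \emph{shatters} $\cA\subset\F_p$ if every $\cB\subset\cA$ equals $\cR\cap\cA$ for some $\cR\in\cF$. The \emph{complexity} of $\cF$ is the largest $n$ such that $\cF$ shatters all sets with $n$ elements.
\end{definition}

Let $\cP_1$ be the set of polynomials of degree at most $d$, $\cP_2$ the set of squarefree ones, and $\cP_3$ the set of products of $d$ distinct monic linear factors. Put $\cF_i(S,d)=\{\cR(f,S):f\in\cP_i\}$ and let $K_i(S,d)$ be its complexity.

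Balasubramanian, Dartyge and Mosaki \cite{BDM} showed that $K_3(S,d)$ tends to infinity with $p$ when $S$ consists of the inverses of a dense interval. If one knows only that $S$ and its complement $S^c$ are dense, the bounds of \cite{DMS,BDM} for large $p$ are $K_1,K_2\ge d+2$ and $K_3\ge d-1$. These are close to what interpolation gives, and it is pointed out in \cite{BDM} that nothing better was available even for intervals.

The same difficulty has since appeared in two other subjects. One is the worst case of the optimal polynomial intersection problem \cite{DQI,SW1}, where one seeks a polynomial of low degree through prescribed sets. The other is Shamir's scheme with threshold $k$. There the secret is $P(0)$, for a random $P$ of degree less than $k$, and the $n$ shares are other values of $P$. Benhamouda, Degwekar, Ishai and Rabin \cite{BDIR} conjectured that, over prime fields, one bit leaked from each share reveals almost nothing about the secret when $k/n$ is any positive constant.

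Klein and Komargodski \cite{KK} reached $k/n=0.69$. Sun and Wootters \cite{SW2} and Nguyen \cite{Ng} went below $1/2$. Zhang, Wang and Kong \cite{ZWK} have just proved the conjecture, for all $p>n$ and all evaluation points; their paper gives a fuller history. To our knowledge, all the results that allow arbitrary sets or arbitrary leakage functions concern a fixed ratio $k/n$.

When $p$ is polynomial in $n$ there is little room left, since Nielsen and Simkin \cite{NS} showed that resilience fails at thresholds of order $n/\log n$. For large $p$ their obstruction disappears. We show that a power of $n$ can then be gained. The mean value of a function $u$ is denoted by $\bar u$.

\begin{theo}\label{main}
There is an absolute constant $c\in(0,1/100)$ with the following property. Let $n\ge n_0$, $k\ge n^{1-c}$, and let $p\ge p_0(n)$ be prime. Let $P$ be uniform among the polynomials of degree less than $k$ over $\F_p$. For all $u_1,\ldots,u_n:\F_p\to[0,1]$,
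\begin{equation}\label{eqmain}
\Big|\E\prod_{i=1}^nu_i(P(i))-\prod_{i=1}^n\bar u_i\Big|\le\exp(-n^{1-20c})\prod_{i=1}^n(\bar u_i+n^{-22c}).
\end{equation}
\end{theo}

In particular, if $|S_i|\ge n^{-c}p$ for every $i$, then
\begin{equation}\label{boxes}
\Pr\big(P(i)\in S_i\ \text{for all}\ i\big)=\Big(1+O\big(\exp(-\tfrac12n^{1-20c})\big)\Big)\prod_{i=1}^n\frac{|S_i|}p .
\end{equation}
So the polynomial intersection problem at consecutive points always has a perfect solution at rate $n^{-c}$. The letter $c$ denotes the same constant throughout. For the three families above we obtain the following.

\begin{theo}\label{shatter}
Let $d\ge d_0$, $p\ge p_0(d)$ and $\min(|S|,|S^c|)\ge d^{-c}p$. Then $\cF_3(S,d)$, and hence also $\cF_2(S,d)$ and $\cF_1(S,d)$, shatters every arithmetic progression of length at most $d^{1+c}$.
\end{theo}

For Shamir's scheme with its usual evaluation points, the consequence is as follows.

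\begin{theo}\label{shamir}
Let $n\ge n_0$, $k\ge n^{1-c}+1$ and $p\ge p_0(n)$. Let $g_1,\ldots,g_n$ be functions on $\F_p$, each taking at most $n^c$ values. For $\sigma\in\F_p$ let $P_\sigma$ be uniform among the polynomials of degree less than $k$ with $P_\sigma(0)=\sigma$. For any two values of $\sigma$, the laws of $(g_i(P_\sigma(i)))_{i\le n}$ are at total variation distance at most $\exp(-\frac12n^{1-20c})$.
\end{theo}

A fixed power is the right kind of gain, however large $p$ may be.

\begin{prop}\label{interval}
Let $S=\{0,\ldots,(p-1)/2\}$ and $d\ge2$. The progressions shattered by $\cF_1(S,d)$ have length $O(d^2\log d)$, so that $K_1(S,d)\ll d^2\log d$. If $k\le n<p$, $n\ge2$, and every $g_i$ is the indicator of $S$, then for some two secrets the distance in Theorem \ref{shamir} is $1-O(k^2\log n/n)$.
\end{prop}

Our results have three limitations. The constant $c$ is very small. We give no explicit value of $p_0$. Finally, the points must lie in a short arithmetic progression. Thus we do not prove that $K_i(S,d)\ge d^{1+c}$, which would require arbitrary points, and Theorem \ref{shamir} does not contain the theorem of \cite{ZWK}.

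The main step is an analogue of Theorem \ref{main} for real polynomials modulo $1$. It is uniform in the dimension and requires no regularity of the functions.

\begin{theo}\label{torus}
Let $n\ge n_0$, $k\ge n^{1-c}$ and $\eta=n^{-24c}$. Let $T$ be a torus and $\Theta(X)=\sum_{t<k}\alpha_t\binom Xt$, where the $\alpha_t$ are independent and uniform in $T$. For all measurable $u_1,\ldots,u_n:T\to[0,1]$,
$$\Big|\E\prod_{i=1}^nu_i(\Theta(i))-\prod_{i=1}^n\bar u_i\Big|\le\exp(-n^{1-19c})\prod_{i=1}^n(\bar u_i+\eta).$$
\end{theo}

Repeated use of the Cauchy--Schwarz inequality costs a factor $2^{n/k}$ in the exponent, which is prohibitive here. Instead we place the frequencies in $\Z_\ell$, for a fixed auxiliary prime $\ell$, and remove them one valuation and one residue class of indices at a time. Each step leads to a problem on at most $k$ points, where Parseval's identity applies. The saving comes from a bound for the number of approximate relations between the frequencies, proved in Section 2.

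Counting relations between large Fourier coefficients is the role played by list recovery in \cite{SW2,Ng,ZWK}, and the sine bound of Section 3.3 was used in this context in \cite{BDIR}. The work at many $\ell$-adic scales was suggested by efficient congruencing \cite{Wo}, and the localised test polynomials by \cite{BEK}. The passage from tori to $\F_p$, in Section 4, uses Szegedy's higher order characters \cite{Sz} and the theorem of Green, Tao and Ziegler \cite{GTZ}. The applications occupy Sections 5 and 6.

We write $\e(x)=\exp(2\pi ix)$, and $v$ for the $\ell$-adic valuation. We often use the fact that a polynomial of degree less than $m$ which maps $\Z$ into $\Z_\ell$ is a $\Z_\ell$-linear combination of the $\binom Xt$, $t<m$.

\section{Upper bounds for the number of $\ell$-adic vectors with given moments}

\subsection{Statement of the bound}

A \emph{ball of level $y$} is a class modulo $\ell^y$ in $\Z_\ell$. A \emph{marking} selects, in every ball of every level $y\ge0$, one of its $\ell$ sub-balls of level $y+1$. An element of $\Z_\ell$ has an \emph{exception} at level $y$ if its ball of level $y+1$ is not selected.

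We consider vectors $\xi=(\xi_x)_{0\le x<\ell^s}$ over $\Z_\ell$, with one marking for each coordinate. Their exceptions are pairs $(x,y)$, and their \emph{moments} are $\mu_t(\xi)=\sum_x\xi_x\binom xt$. Put $\Gamma(m)=\lceil m\ell^{-2/3}\rceil$.

\begin{definition}
For integers $s,w\ge0$ and $m\ge1$, let $N(s,m,w)$ be the least $N$ with the following property. Choose any markings, any integer $0\le b\le m$, and any values of $\mu_0,\ldots,\mu_{m-1}$ modulo $\ell^{b+\Gamma(m)}$. Then the vectors with these moments, and with at most $w$ exceptions at levels below $b+\Gamma(m)$, lie in at most $N$ classes modulo $\ell^b$.
\end{definition}

\noindent\textbf{Remark.} Affine maps send balls to balls, so the definition also applies in the following situation. The vector $\xi$ is known modulo $\ell^y$. For fixed units $\epsilon_x$, the sums $\sum_x\epsilon_x\xi_x\binom xt$, $t<m$, are known modulo $\ell^{y+b+\Gamma(m)}$. There are at most $w$ exceptions at levels in $[y,y+b+\Gamma(m))$. Then $\xi$ has at most $N(s,m,w)$ possible values modulo $\ell^{y+b}$.

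\begin{prop}\label{count}
There are a prime $\ell$ and constants $A>0$, $0<\theta<1/200$ such that, with $\beta=20\theta$, for every $L\ge1+s+\log(m+w)$,
\begin{equation}\label{eqcount}
\log N(s,m,w)\le AL^2(1-\theta)^s\ell^{(1-\beta)s}\,\frac{w^{1+\beta}}m .
\end{equation}
\end{prop}

We define $c$ by $1-\theta=\ell^{-100c}$. For $M=\ell^s$, $R\ge1$ and $w\le RM$, the proposition gives
\begin{equation}\label{count2}
\log N(s,m,w)\le AL^2R^2M^{2-100c}/m .
\end{equation}
Vectors with very few exceptions are handled by interpolation.

\begin{lemma}\label{vdm}
Suppose that $\mu_t(\xi)\equiv0\bmod\ell^h$ for $t<m$, and that $\xi_x\equiv0\bmod\ell^h$ outside a set $K$ with $|K|\le m$. Then $v(\xi_x)\ge h-s|K|$ for all $x$.
\end{lemma}

\begin{proof}
For $x\in K$, test $\xi$ against $\prod_{x'\in K\setminus\{x\}}(X-x')$. The value of this polynomial at $x$ has valuation at most $s|K|$.
\end{proof}

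\subsection{Choice of the delays}

We shall split the indices $x$ into classes modulo $\ell$ and read each class in successive slices of levels. A class which waits while the others advance has more moments at its disposal. It costs the others an amount proportional to its current lag. A random delay with tail $1/u$ has bounded expected cost at each instant, while its mean is logarithmically large. This is the source of the saving.

\begin{lemma}\label{delay}
Let $\theta$ be small enough, $\beta=20\theta$, and $\ell$ large enough in terms of $\theta$. Let $\kappa_{a,q}\in[0,\ell]$, for $0\le a<\ell$ and $0\le q\le Q$ with $Q\le\ell^2$, have sum at most $(1+\theta)\ell$. There are integers $0\le j_{a,q}\le\ell^{1/4}$ such that
\begin{equation}\label{load}
\sum_{a,q:\ 0<\tau-q\le j_{a,q}}(\tau-q)\le2\ell\qquad\text{for every }\tau\in\Z,
\end{equation}
\begin{equation}\label{gain}
\sum_{a,q}\frac{\kappa_{a,q}^{1+\beta}}{1-6\theta+\theta j_{a,q}}\le(1-2\theta)\ell .
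\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ satisfy $\Pr(Z\ge u)=1/u$ for $u\ge1$. With independent copies $Z_{a,q}$, put $j_{a,q}=\lfloor\min(\kappa_{a,q}Z_{a,q},\ell^{1/4})\rfloor$.

For fixed $\tau$, the pairs $(a,q)$ contribute independently to \eqref{load}. Each contribution lies in $[0,\ell^{1/4}]$ and has mean at most $\kappa_{a,q}$. Only $O(\ell^2)$ values of $\tau$ matter. By Chernoff's inequality, the probability that \eqref{load} fails tends to $0$ as $\ell\to\infty$.

We claim that, for $0\le\kappa\le\ell$,
\begin{equation}\label{one}
\E\,\frac{\kappa^\beta}{1-7\theta+\theta\min(\kappa Z,\ell^{1/4})}\le1-5\theta .
\end{equation}

$\bullet$ If $\kappa\le1/2$, the left side is at most $2^{-20\theta}/(1-7\theta)$. This suffices because $20\log2>12$.

$\bullet$ If $1/2\le\kappa\le400^8$, then $\kappa^\beta=1+O(\theta)$. The denominator is at least $1-7\theta+Z'$, where $Z'=\min(\theta Z/2,1)$. Its inverse is therefore at most $(1-7\theta)^{-1}-Z'/2$. Since $\E Z'\ge\frac\theta2\log\frac1\theta$, we get \eqref{one} for small $\theta$.

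$\bullet$ If $400^8\le\kappa\le\ell$, put $z=\theta\kappa^{1/4}\ge24\theta$. The denominator is at least $1-7\theta+z$. By concavity,
$$\kappa^\beta\le1+160\theta\kappa^{1/8}\le1+0.4z\le(1-5\theta)(1-7\theta+z).$$

By \eqref{one}, the left side of \eqref{gain} has mean at most $(1-4\theta)\ell$. Markov's inequality shows that \eqref{gain} holds with probability at least $2\theta$. So both conditions can be met when $\ell$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{count}}

We fix $\theta$ as in Lemma \ref{delay}. We then choose $\ell$, an integer $m_0$, and $A$, each large in terms of the preceding constants. Let $\Pi$ be the right side of \eqref{eqcount}. We argue by induction on $s$.

If $s=0$ or $w=0$, then $N=1$. So let $s,w\ge1$, and note that $\Pi\ge AL^2w/m$. Fix the markings, the moments and $b\ge1$, and put $h=b+\Gamma(m)$.

A vector is determined modulo $\ell^b$ by its exceptions and the sub-balls taken there. Hence $\log N\le w\log(1+m\ell^{s+1})$, which settles the case $m\le m_0$. Next, two admissible vectors agree modulo $\ell^h$ outside a set of at most $2w$ coordinates. If $2ws\le\Gamma(m)$, Lemma \ref{vdm} gives $N=1$. We may therefore assume that $m>m_0$ and $m\le2\ell Lw$. In particular,
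\begin{equation}\label{Pi}
\Pi\ge AL/(2\ell).
\end{equation}

\medskip\noindent\emph{The plan of a vector.}
Put $B=\lfloor\theta m/\ell\rfloor$ and $B'=\lfloor\theta B\rfloor$. For an integer $y_0\in(-B,0]$ let $y_q=y_0+qB$. Let $q_1$ be the last index with $y_{q_1}<b$, and let $Q=q_1+\lfloor\ell^{1/4}\rfloor$. Then $Q\le\ell^2$ and $y_{Q+1}+B'\le h$.

Given an admissible $\xi$, let $w_{a,q}$ count its exceptions $(x,y)$ with $x\equiv a\bmod\ell$ and $y_q\le y<y_{q+1}+B'$. By averaging we can choose $y_0$ so that $\sum_{a}\sum_{q\le Q}w_{a,q}\le(1+\theta)w$. Apply Lemma \ref{delay} with $\kappa_{a,q}=\ell w_{a,q}/w$, and set
$$m_{a,q}=\lceil(1-6\theta+\theta j_{a,q})m/\ell\rceil .$$
Since $\ell$ and $m_0$ are large,
\begin{equation}\label{sizes}
B\le m_{a,q}\le m\ell^{-3/4},\qquad\Gamma(m_{a,q})\le B',\qquad\frac{\ell\,m_{a,q}}{\ell-1}\le(1-5\theta)\frac m\ell+Bj_{a,q}.
\end{equation}
We call $(y_0,(w_{a,q}),(j_{a,q}))$ the \emph{plan} of $\xi$. There are at most $\exp(A_1L)$ plans, where $A_1$ depends only on $\ell$. We claim that the vectors with a given plan lie in at most
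\begin{equation}\label{prodN}
\prod_{a,q}N(s-1,m_{a,q},w_{a,q})
\end{equation}
classes modulo $\ell^b$.

\medskip\noindent\emph{The order of reading.}
To \emph{read} $(a,q)$ means to specify $\xi_x$ modulo $\ell^{y_{q+1}}$ for all $x\equiv a\bmod\ell$. Put $\tau_{a,q}=\max_{q'\le q}(q'+j_{a,q'})$. We read the pairs with $\tau_{a,q}\le Q$ in the lexicographic order of $(\tau_{a,q},q,a)$. For each $a$ the indices $q$ come in increasing order. All pairs with $q\le q_1$ are read, so in the end $\xi$ is known modulo $\ell^b$.

Consider the moment when $(a,q)$ is about to be read, and write $\tau=\tau_{a,q}$. For $a'\ne a$ let $q(a')\le Q+1$ be the first unread index. Thus the class $a'$ is known up to level $y_{q(a')}$. Define its lag by $\lambda_{a'}=\max(0,\tau-q(a'))$.

If $\lambda_{a'}>0$, then $\tau_{a',q(a')}\ge\tau$. Hence some $q'\le q(a')$ satisfies $\lambda_{a'}\le\tau-q'\le j_{a',q'}$. By \eqref{load}, it follows that $\sum_{a'}\lambda_{a'}\le2\ell$. Put $y^*=y_{q+1}+\Gamma(m_{a,q})\le h$. As $q\le\tau-j_{a,q}$ and $q(a')\ge\tau-\lambda_{a'}$, we have
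\begin{equation}\label{lag}
y^*-y_{q(a')}\le B(2+\lambda_{a'}-j_{a,q}).
\end{equation}

\medskip\noindent\emph{The test polynomials.}
Put $E_{a'}=\lceil(1-5\theta)m/\ell\rceil+B(2+\lambda_{a'})$ and, for $t<m_{a,q}$,
$$R_t(X)=\ell^{h-y^*}\binom{(X-a)/\ell}{t}\prod_{a'\ne a}(X-a')^{E_{a'}}.$$
Its degree is at most $m\ell^{-3/4}+(1-5\theta)m+\ell+4\theta m<m$.

At an integer $x\equiv a'\not\equiv a\bmod\ell$, the binomial coefficient has valuation $-t-v(t!)\ge-t\ell/(\ell-1)$. By \eqref{sizes} and \eqref{lag},
$$v(R_t(x))\ge h-y_{q(a')}\ge0 .$$
At $x=a+\ell x'$ we have $R_t(x)=\ell^{h-y^*}\epsilon_{x'}\binom{x'}t$, with a unit $\epsilon_{x'}$ independent of $t$.

So $R_t$ maps $\Z$ into $\Z_\ell$, and $\sum_x\xi_xR_t(x)$ is known modulo $\ell^h$. The terms with $x\not\equiv a$ are also known modulo $\ell^h$. Therefore the sums $\sum_{x'}\epsilon_{x'}\xi_{a+\ell x'}\binom{x'}t$ are known modulo $\ell^{y^*}$. By the Remark, reading $(a,q)$ has at most $N(s-1,m_{a,q},w_{a,q})$ outcomes. This proves the claim.

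\medskip\noindent\emph{Conclusion.}
By \eqref{gain},
$$\sum_{a,q}\frac{w_{a,q}^{1+\beta}}{m_{a,q}}\le(1-2\theta)\ell^{1-\beta}\frac{w^{1+\beta}}m .$$
The induction hypothesis, with the same $L$, bounds the logarithm of \eqref{prodN} by $\frac{1-2\theta}{1-\theta}\Pi\le(1-\theta)\Pi$. By \eqref{Pi}, we have $A_1L\le\theta\Pi$ for large $A$. Summing over the plans gives \eqref{eqcount}. \qed

\section{The case of a torus, proof of Theorem \ref{torus}}

\subsection{First steps}

Fixing the top coefficients of $\Theta$ only translates the $u_i$, so we may take $k=\lceil n^{1-c}\rceil$. Let $n'$ be the least power of $\ell$ above $n$. We use all indices $0\le i<n'$, with $u_i=1$ at the new ones. Write $n'=\ell^{s+s'}$, where $M=\ell^s$ satisfies $k/\ell<M\le k$. Put
$$m=\Big\lfloor\frac k{(s'+3)\ell^{s'}}\Big\rfloor,\quad D=\Big\lfloor\frac m{10s}\Big\rfloor,\quad r=n^{3c},\quad I=\lceil n^{25c}\rceil,\quad\Delta=\Big\lfloor\frac m{4I}\Big\rfloor,$$
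and $h_j=(I+j)\Delta$ for $0\le j\le I$. Then $M=n^{1-c+o(1)}$, both $m$ and $D$ are $n^{1-2c+o(1)}$, and $m/5\le h_j\le m/2$.

Let $\cU$ be the least constant such that
\begin{equation}\label{U}
\E\prod_{i<n'}u_i(\Theta(i))\le\cU\prod_{i<n'}(\bar u_i+\eta)
\end{equation}
for all measurable $u_i:T\to[0,1]$. It is finite, being at most $\eta^{-n'}$. We shall bound the error in terms of $\cU$, for arbitrary such $u_0,\ldots,u_{n'-1}$, and deduce that $\cU\le2$.

Write $T=(\R/\Z)^g$. Choose $\omega_1,\ldots,\omega_g\in\Z_\ell$ linearly independent over $\Q$, and embed the frequencies in $\Z_\ell$ by $\iota(\nu)=\sum\nu_t\omega_t$. Let $\gamma_y\in T$ be the point with $\e(\nu\cdot\gamma_y)=\e(\iota(\nu)/\ell^y)$ for all $\nu\in\Z^g$. The part of the Fourier series of $u$ with $\iota(\nu)\equiv\xi\bmod\ell^y$ is
\begin{equation}\label{proj}
u[\xi,y](z)=\ell^{-y}\sum_{\lambda\bmod\ell^y}u(z+\lambda\gamma_y)\,\e(-\lambda\xi/\ell^y).
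\end{equation}
Put $u^{(y)}=u[0,y]$. It has values in $[0,1]$ and mean $\bar u$, and $|u[\xi,y]|\le u^{(y)}$. Moreover $u^{(0)}=u$, and $u^{(y)}\to\bar u$ in $L^2$ because $\iota$ is injective.

For $y=0,1,\ldots$ we replace the $u_i^{(y)}$ by the $u_i^{(y+1)}$, one class $a\bmod\ell^{s'}$ of indices at a time. Fix such a step $(y,a)$, with $0\le a<\ell^{s'}$, and write $i_x=a+\ell^{s'}x$ for $0\le x<M$. The error of this step is $\E(GF)$, where
$$G=\prod_xu_{i_x}^{(y)}(\Theta(i_x))-\prod_xu_{i_x}^{(y+1)}(\Theta(i_x)).$$
Here $F$ is the product over the other indices $i$, each factor being $u_i^{(y)}(\Theta(i))$ or $u_i^{(y+1)}(\Theta(i))$. The quantities
$$\Omega_{y,a}=\sum_x\|u_{i_x}^{(y)}-u_{i_x}^{(y+m)}\|_2^2$$
will allow us to sum these errors. Indeed, Parseval's identity gives
\begin{equation}\label{Omega}
\sum_{y,a}\Omega_{y,a}\le mn'.
\end{equation}

A vector $\zeta\in(\Z/\ell^h\Z)^M$, with $1\le h\le m$, is said to have \emph{depth} $h$. It is \emph{primitive} if $\zeta\not\equiv0\bmod\ell$. Put
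$$G_\zeta=\prod_xu_{i_x}[\ell^y\zeta_x,y+h](\Theta(i_x)),\qquad W_x(\zeta_x)=\|u_{i_x}[\ell^y\zeta_x,y+h]\|_2^2,$$
and $W(\zeta)=\prod_xW_x(\zeta_x)$. At each depth, $G$ is the sum of the $G_\zeta$ with $\zeta$ primitive. Each $W_x$ is a measure on $\Z_\ell$ of mass at most $1$. Since $M\le k$, the points $\Theta(i_x)$ are independent and uniform. So the $G_\zeta$ of a given depth are orthogonal, and $\|G_\zeta\|_2^2=W(\zeta)$.

\begin{lemma}\label{local}
There are units $\epsilon_x$ such that, for $\zeta$ of depth $h$, we have $\E(G_\zeta F)=0$ unless
\begin{equation}\label{rel}
\sum_x\epsilon_x\zeta_x\binom xt\equiv0\bmod\ell^h\qquad(0\le t<m).
\end{equation}
\end{lemma}

\begin{proof}
Put $E=(s'+2)m$, $\sigma=v((\ell^{s'}-1)!)$ and
$$R_t(X)=\ell^{-E\sigma}\binom{(X-a)/\ell^{s'}}t\prod_{0\le a'<\ell^{s'},\ a'\ne a}(X-a')^E.$$
Its degree is less than $k$. The sum $\sum_{a'\ne a}v(i-a')$ equals $\sigma$ if $i\equiv a\bmod\ell^{s'}$, and is at least $\sigma+1$ for all other integers $i$. The binomial coefficient has valuation at least $-(s'+1)m$. Hence $R_t$ maps $\Z$ into $\Z_\ell$, we have $R_t(i_x)=\epsilon_x\binom xt$ with units $\epsilon_x$, and $v(R_t(i))\ge m$ outside the class $a$.

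The law of $\Theta$ is invariant under addition of $R_t(X)\gamma_{y+h}$. This leaves $F$ unchanged, since its arguments move by multiples of $\gamma_y$. It multiplies $G_\zeta$ by $\e(\ell^{-h}\sum_x\epsilon_x\zeta_x\binom xt)$.
\end{proof}

We call a primitive solution of \eqref{rel} a \emph{relation}. Lemma \ref{vdm}, applied modulo $\ell^{\lceil m/8\rceil}$, shows that
\begin{equation}\label{support}
\text{a relation of depth at least $m/5$ has more than $D$ coordinates with $v(\zeta_x)<m/8$.}
\end{equation}

Call $\zeta$ \emph{stable} if it has depth $h_j$ for some $1\le j\le I$, and
$$W(\zeta)\ge e^{-rM},\qquad W(\zeta)\ge e^{-rM/I}\,W(\zeta\bmod\ell^{h_{j-1}}).$$
Let $\cZ_1$ be the set of stable primitive vectors with no stable reduction of smaller depth. Let $\cZ_2$ be the set of primitive vectors of depth $m$ with no stable reduction. Then $G=\sum_{\zeta\in\cZ_1\cup\cZ_2}G_\zeta$. By Lemma \ref{local}, only relations contribute to $\E(GF)$.

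\subsection{The contribution of $\cZ_2$}

Every $\zeta\in\cZ_2$ satisfies $W(\zeta\bmod\ell^{h_I})<e^{-rM}$. Otherwise the first condition of stability would hold at every $h_j$, and the second would fail $I$ times in a row. This would itself force $W(\zeta\bmod\ell^{h_I})<e^{-rM}$.

Split the coordinates into at most $2M/D$ sets $K$ of size at most $D$. For each $\zeta\in\cZ_2$, one of these sets satisfies
$$\prod_{x\in K}W_x(\zeta_x\bmod\ell^{h_I})<e^{-rD/2}.$$
By Lemma \ref{vdm}, two relations of depth $m$ which agree outside $K$ also agree on $K$ modulo $\ell^{h_I}$. Let $\Sigma$ be the sum of $W(\zeta)$ over the relations in $\cZ_2$. Summing first over the coordinates in $K$, we get $\Sigma\le Me^{-rD/2}$.

By \eqref{support}, these relations have at least four non-zero coordinates, so we also have $\Sigma\le\Omega_{y,a}^4$. As $|F|\le1$, orthogonality bounds the contribution of $\cZ_2$ by
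\begin{equation}\label{Z2}
\Sigma^{1/2}\le Me^{-rD/8}\,\Omega_{y,a}.
\end{equation}

\subsection{The contribution of $\cZ_1$}

We first count the stable relations of depth $h_j$. In the coordinate $x$, select in each ball a sub-ball of largest $W_x$-measure. An exception divides the measure by at least $2$, so a stable vector has at most $2rM$ exceptions.

Apply the Remark of Section 2.1, with $\Delta$ moments, to the successive intervals of $\Delta$ levels below $h_{j-1}$. This is possible because $h_{j-1}+\Gamma(\Delta)\le h_j$. It leaves at most $N(s,\Delta,\lfloor2rM\rfloor)^{2I}$ values of $\zeta$ modulo $\ell^{h_{j-1}}$. Each of them has at most $e^{rM/I}$ stable lifts of depth $h_j$.

By \eqref{count2}, the logarithm of the total number of stable relations is at most
\begin{equation}\label{number}
\log I+\frac{rM}I+O\Big(\frac{Ir^2M^{2-100c}\log^2n}\Delta\Big)\le n^{1-23c+o(1)}+n^{1-43c+o(1)}\le n^{1-22c}.
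\end{equation}
If a stable relation exists, then by \eqref{support} it has a non-zero coordinate with $W_x(\zeta_x)\ge e^{-rM/D}$. In that case
\begin{equation}\label{exists}
\Omega_{y,a}\ge e^{-rM/D}.
\end{equation}

Now let $\zeta$ be a stable relation of depth $h$. Take $x$ with $v(\zeta_x)<m/8$, and write $u=u_{i_x}$ and $\psi=|u[\ell^y\zeta_x,y+h]|$. The exponential in \eqref{proj} is uniformly distributed on a group of at least $\ell^{m/20}$ roots of unity. It can thus be coupled with a uniform point of the unit circle, at distance at most $\eta/4$.

A variable with values in $[0,1]$ and mean $\alpha$ has correlation at most $\sin(\pi\alpha)/\pi$ with such a point, the extreme case being the indicator of an arc. Therefore
$$\psi\le\frac{\sin(\pi u^{(y+h)})}\pi+\frac\eta4\le\frac12 .$$
Jensen's inequality and the bound $\sin(\pi\alpha)/\pi\le\alpha-\alpha^3/2$ give
$$\bar\psi+\frac\eta2\le\bar u+\eta-\Big(\frac{\bar u^3}2+\frac\eta4\Big)\le\Big(1-\frac{\eta^{2/3}}8\Big)(\bar u+\eta).$$
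The last step uses $3\bar u\eta^{2/3}\le\bar u^3+2\eta$.

We apply \eqref{U} with the functions $2\psi$ at $D$ such coordinates, and with $u_{i_x}^{(y+h)}$ at the other coordinates of the class. This gives
\begin{equation}\label{Z1}
|\E(G_\zeta F)|\le\cU\,e^{-D\eta^{2/3}/8}\prod_{i<n'}(\bar u_i+\eta).
\end{equation}

\subsection{End of the proof}

We sum over all steps. By \eqref{Omega} and \eqref{exists}, at most $mn'e^{rM/D}$ steps have a stable relation. With \eqref{Z2}, \eqref{number} and \eqref{Z1}, the total error is at most
$$mn'Me^{-rD/8}+mn'\exp\Big(\frac{rM}D+n^{1-22c}-\frac{D\eta^{2/3}}8\Big)\,\cU\prod_{i<n'}(\bar u_i+\eta).$$
We have $rD=n^{1+c+o(1)}$, so the first term is less than $e^{-n}\eta^{n'}$. Also $rM/D=n^{4c+o(1)}$ and $D\eta^{2/3}=n^{1-18c+o(1)}$. Hence
$$\Big|\E\prod_{i<n'}u_i(\Theta(i))-\prod_{i<n'}\bar u_i\Big|\le\varepsilon(1+\cU)\prod_{i<n'}(\bar u_i+\eta),\qquad\varepsilon=\exp(-n^{1-18c+o(1)}).$$
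This holds for all choices of the $u_i$. So $\cU\le1+\varepsilon(1+\cU)$, and $\cU\le2$. The added indices contribute a factor at most $(1+\eta)^{n'}=\exp(O(n^{1-24c}))$. Theorem \ref{torus} follows. \qed

\section{The case of $\F_p$, proof of Theorem \ref{main}}

As before we may take $k=\lceil n^{1-c}\rceil$. Fix a large $n$ and suppose that \eqref{eqmain} fails for infinitely many primes. Let $\F$ be a non-principal ultraproduct of these fields. It has characteristic zero.

Each $\F^j$ carries its Loeb probability measure. Surjective affine maps preserve these measures, and Fubini's theorem holds for them; see \cite{Sz}. The counterexamples give measurable functions $u_i:\F\to[0,1]$ for which the left side of \eqref{eqmain} is at least the right side. We shall show that it is strictly smaller. All $\sigma$-algebras are completed, and we write $\partial_tu(x)=u(x+t)\overline{u(x)}$.

\subsection{Characters of higher order}

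Let $\fB_j$ be the $\sigma$-algebra on $\F^j$ generated by the functions that omit one variable. For a bounded function $\Psi$ on $\F^j$ and $y=(y^0,y^1)\in(\F^{j-1})^2$, put
$$g_y(h)=\prod_{\omega\in\{0,1\}^{j-1}}\mathcal C^{|\omega|}\Psi(h,y_1^{\omega_1},\ldots,y_{j-1}^{\omega_{j-1}}),\qquad\|\Psi\|_\square^{2^j}=\int\Big|\int g_y(h)\,dh\Big|^2dy,$$
where $\mathcal C$ is complex conjugation. It is standard that $\Psi$ is orthogonal to $\fB_j$ if and only if $\|\Psi\|_\square=0$.

The Gowers norm $\|u\|_{U^j}$ is the box norm of $u(h_1+\cdots+h_j)$. Let $\fF_{j-1}$ be the $\sigma$-algebra on $\F$ whose measurable functions are the $u$ for which $u(h_1+\cdots+h_j)$ is $\fB_j$-measurable. These algebras are translation invariant and increasing, and $\fF_0$ is trivial.

The projection of $u(h_1+\cdots+h_j)$ on $\fB_j$ is invariant under the translations of sum zero. So it is a function of the sum, and equals $\E(u|\fF_{j-1})(h_1+\cdots+h_j)$. In particular, $u$ is orthogonal to $\fF_{j-1}$ exactly when $\|u\|_{U^j}=0$.

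A \emph{character of order $j$} is a measurable function $\chi$ on $\F$, of modulus $1$, such that $\partial_t\chi$ is $\fF_{j-1}$-measurable for every $t$. The next lemma belongs to Szegedy's theory \cite{Sz}. For completeness we derive it from the following result.

\begin{theo}[Green, Tao and Ziegler \cite{GTZ}]\label{gtz}
For $j\ge1$ and $\delta>0$ there is a finite collection of $j$-step nilmanifolds with the following property. If $|f|\le1$ on $[N]$ and $\|f\|_{U^{j+1}[N]}\ge\delta$, then $f$ has correlation $\gg_{j,\delta}1$ with a nilsequence $\Phi(g^xx_0)$ on one of these nilmanifolds, where $|\Phi|\le1$ and $\Phi$ has Lipschitz constant $O_{j,\delta}(1)$.
\end{theo}

We also use two standard properties of nilsequences of degree $j$ and bounded complexity \cite[Sections 3 and 7]{GT}. They are uniformly approximated by sums of boundedly many such sequences having a vertical frequency. If $\phi$ has a vertical frequency, then $\partial_t\phi$ is a nilsequence of degree $j-1$, with complexity bounded independently of $t\in\Z$.

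\begin{lemma}\label{generate}
For $j\ge1$, $\fF_j$ is generated by $\fF_{j-1}$ and the characters of order $j$.
\end{lemma}

\begin{proof}
Let $\fF_j'$ be the algebra that they generate. If $\|u\|_{U^{j+1}}=0$, then $\partial_tu$ is orthogonal to $\fF_{j-1}$ for almost every $t$. For a character $\chi$ of order $j$ we get $|\langle u,\chi\rangle|^2=\int\langle\partial_tu,\partial_t\chi\rangle\,dt=0$. So $\fF_j'\subset\fF_j$.

Identify $\F_p$ with $\{1,\ldots,p\}$. We show by induction on $j$ that every ultralimit $\phi$ of nilsequences of degree $j$ and bounded complexity is $\fF_j'$-measurable. The functions $\e(\alpha x)$ and the indicators of intervals are approximated in $L^2$ by combinations of boundedly many additive characters of $\F_p$. Their limits are thus $\fF_1'$-measurable. This settles $j=1$.

For $j\ge2$ we may assume that $\phi$ is non-zero and has a vertical frequency. Addition of $t$ modulo $p$ is an integer translation on each of two intervals. So, by induction, $\phi(x+t)\overline{\phi(x+t')}$ is $\fF_{j-1}$-measurable for all $t,t'\in\F$.

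Countably many sets $\{x:\phi(x+t_r)\ne0\}$ cover almost all of $\F$, since a union of this kind of maximal measure is translation invariant. Put $\chi(x)=\phi(x+t_r)/|\phi(x+t_r)|$, where $r$ is the first index for which this is defined. This index is an $\fF_{j-1}$-measurable function of $x$. Hence $\chi$ is a character of order $j$, and $\phi\overline\chi$ is $\fF_{j-1}$-measurable. This completes the induction.

Finally, let $u$ be bounded and orthogonal to $\fF_j'$. Cut $\F_p$ into $O_j(1)$ intervals, short enough for the Gowers norms modulo $p$ and in $\Z$ to be proportional. By Theorem \ref{gtz}, the restriction of $u$ to each interval has $U^{j+1}$ norm zero. So $u$ is orthogonal to $\fF_j$.
\end{proof}

Let $V_j$ be the group of characters of order $j$ modulo the $\fF_{j-1}$-measurable ones, written additively. Its elements are analogous to the symbols of \cite{GTZ}, and part (i) below is also found in \cite{Sz}.

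\begin{lemma}\label{symbol}
(i) The group $V_j$ is torsion-free, and a character with non-zero class is orthogonal to $\fF_{j-1}$.

(ii) Let $\chi_i$ be characters of order $j$, and let $b_i$ be bounded and $\fF_{j-1}$-measurable. If $\int\prod_{i=1}^n(b_i\chi_i)(P(i))\,dP\ne0$, then $\sum_ii^r[\chi_i]=0$ for $0\le r<k$.
\end{lemma}

\begin{proof}
Consider the functions $\Psi$ on $\F^j$, of modulus $1$, such that $\partial_t\Psi$ is $\fB_j$-measurable for all $t\in\F^j$. Let $[\Psi]$ be the class of $\Psi$ modulo $\fB_j$-measurable functions. Translates have the same class. The map $\chi\mapsto\chi(h_1+\cdots+h_j)$ embeds $V_j$ in the group of these classes.

The function $\overline\Psi\,\E(\Psi|\fB_j)$ is translation invariant, hence constant. Consequently
\begin{equation}\label{dich}
\text{either }[\Psi]=0,\text{ or $\Psi$ is orthogonal to $\fB_j$.}
\end{equation}

For an integer $\lambda\ge1$ put $\Psi_\lambda(h)=\Psi(\lambda h_1,h_2,\ldots,h_j)$. We claim that $[\Psi_\lambda]=\lambda[\Psi]$. Each $\partial_{(t,0,\ldots,0)}\Psi$ has positive box norm. Integrating in $t$ gives $\int\|g_y\|_{U^2}^4dy>0$. For $|g|\le1$, Parseval's identity on $\F_p$ gives
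$$\int\Big|\int g((\lambda+1)h+t_1)\,\overline{g(\lambda h+t_2)}\,\overline{g(h+t_3)}\,dh\Big|^2dt_1dt_2dt_3\ge\max|\hat g|^6\ge\|g\|_{U^2}^{12}.$$
The inequality between the outer terms passes to $\F$. Apply it to $g_y$ and integrate in $y$. We find that some product of translates of $\Psi_{\lambda+1}$, $\overline{\Psi_\lambda}$ and $\overline\Psi$ has positive box norm. By \eqref{dich}, $[\Psi_{\lambda+1}]=[\Psi_\lambda]+[\Psi]$, which proves the claim.

Multiplication of $h_1$ by $\lambda$ is invertible and preserves $\fB_j$. So $\lambda[\Psi]=0$ implies $[\Psi]=0$. With \eqref{dich} this gives (i).

For (ii), replace $P$ by $P+h_1X^r+h_2+\cdots+h_j$ and fix $P$. As functions of $h$, the factors $b_i$ are $\fB_j$-measurable, and the product of the factors $\chi_i$ has class $\sum_ii^r[\chi_i]$. If this class is non-zero, the integral in $h$ vanishes by \eqref{dich}.
\end{proof}

\subsection{Reduction to Theorem \ref{torus}}

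For $u=(u_1,\ldots,u_n)$ put $\Lambda_j(u)=\int\prod_i\E(u_i|\fF_j)(P(i))\,dP$. Thus $\Lambda_0(u)=\prod\bar u_i$.

Let $J=\lceil n/(k-1)\rceil\le2n^c$. Given $i$, split the other indices into $J$ sets of size less than $k$. Choose $Q_1,\ldots,Q_J$ of degree less than $k$, equal to $1$ at $i$, with $Q_t$ vanishing on the $t$-th set. After the substitution $P\mapsto P+\sum h_tQ_t$, all factors but the $i$-th are $\fB_J$-measurable in $h$. So $u_i$ may be replaced by $\E(u_i|\fF_{J-1})$. The integral we have to estimate is therefore $\Lambda_{J-1}(u)$.

Let $\varepsilon=\exp(-n^{1-19c})$. We claim that, for functions with values in $[0,2]$,
\begin{equation}\label{step}
|\Lambda_j(u)-\Lambda_{j-1}(u)|\le\varepsilon\,\Lambda_{j-1}(u+2\eta).
\end{equation}
We may assume that the $u_i$ are $\fF_j$-measurable, and both sides are continuous in $L^1$. By Lemma \ref{generate} and Fej\'er approximation, we may then assume that
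$$u_i(x)=\Phi_i(x,\chi(x)).$$
Here $\chi=(\chi_1,\ldots,\chi_g)$ is a tuple of characters of order $j$, viewed as a map to a torus $T$. Each $\Phi_i(x,\cdot)$ is a trigonometric polynomial of bounded degree, with values in $[0,2]$ and $\fF_{j-1}$-measurable coefficients.

By Lemma \ref{symbol}(i), the classes $[\chi_t]$ generate a free abelian group. After a change of generators we may assume that they form a basis of it. Then $\E(u_i|\fF_{j-1})(x)=\int_T\Phi_i(x,z)\,dz$. Moreover,
$$\Lambda_j(u)=\int\E_\Theta\prod_i\Phi_i\big(P(i),\chi(P(i))+\Theta(i)\big)\,dP .$$
Indeed, inserting $\Theta$ multiplies the term with frequencies $\nu_1,\ldots,\nu_n$ by $\e(\sum_i\nu_i\cdot\Theta(i))$. By Lemma \ref{symbol}(ii), this factor is $1$ whenever the term has non-zero integral. For each $P$ we now apply Theorem \ref{torus} to the functions $\frac12\Phi_i(P(i),\chi(P(i))+\cdot)$. This gives \eqref{step}.

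Since $2J\eta\le n^{-22c}\le1$, we can iterate \eqref{step}. We get $\Lambda_{j-1}(u+2\eta)\le2^{j-1}\prod(\bar u_i+2J\eta)$ for $j<J$, and hence
$$\Big|\Lambda_{J-1}(u)-\prod_i\bar u_i\Big|\le2^J\varepsilon\prod_i(\bar u_i+n^{-22c}).$$
As $2^J\varepsilon<\exp(-n^{1-20c})$, this is the desired contradiction. \qed

\section{Split polynomials and Shamir's scheme, proofs of Theorems \ref{shatter} and \ref{shamir}}

To pass from all polynomials to $\cP_3$ we use the following result.

\begin{theo}[Andrade, Bary-Soroker and Rudnick {\cite[Theorem 1.4]{ABR}}]\label{abr}
Fix $d$ and $t$. Let $h_1,\ldots,h_t\in\F_p[X]$ be distinct and of degree less than $d$, and let $f$ be uniform among the monic polynomials of degree $d$. Up to an error $O_{d,t}(p^{-1/2})$, the factorisation types of $f+h_1,\ldots,f+h_t$ are distributed as the cycle types of $t$ independent uniform permutations of $d$ letters.
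\end{theo}

\begin{proof}[Proof of Theorem \ref{shatter}]
It suffices to treat $\cA=\{x_0+ix_1:1\le i\le n\}$ with $n=\lfloor d^{1+c}\rfloor$ and $x_1\ne0$. Note that $n^{1-c}\le d\le n$. Given $\cB\subset\cA$, let $H(f)$ be the indicator of the event $\cR(f,S)\cap\cA=\cB$.

Let $f$ be uniform among the monic polynomials of degree $d$. Then $f(x_0+x_1X)-x_1^dX^d$ is uniform of degree less than $d$. By \eqref{boxes}, $\E H(f)\ge\frac12d^{-cn}$.

Let $\phi(f)+1/d!$ be the indicator of the event that $f$ splits into linear factors. The function $H$ is a product of $n$ factors. The $i$-th is unchanged when we add to $f$ a polynomial $h_i$ of degree less than $d$ that vanishes at $x_0+ix_1$. Take such $h_i$ independent and uniform. Then $n$ applications of the Cauchy--Schwarz inequality give
$$|\E\,\phi(f)H(f)|^{2^n}\le\E\prod_{\omega\in\{0,1\}^n}\phi\Big(f+\sum_i\omega_ih_i\Big).$$
The $2^n$ shifts are distinct with probability $1-O_d(1/p)$. By Theorem \ref{abr}, the right side is $O_d(p^{-1/2})$.

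The polynomial $f$ has a repeated root with probability $O(1/p)$. So, as $p\to\infty$, the probability that $f\in\cP_3$ and $H(f)=1$ is at least $d^{-cn}/(2\,d!)-o(1)$, which is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shamir}]
Write $P_\sigma=\sigma+XP$, with $P$ uniform of degree less than $k-1$. For each possible outcome $(y_1,\ldots,y_n)$, apply Theorem \ref{main} to the indicators of the sets $\{x:g_i(\sigma+ix)=y_i\}$. Their means do not depend on $\sigma$. Summing over the outcomes, we find that each law is within $\ell^1$ distance
$$\exp(-n^{1-20c})(1+n^{-21c})^n\le\exp(-\tfrac12n^{1-20c})$$
of one and the same product law.
\end{proof}

\section{The case where $S$ is an interval, proof of Proposition \ref{interval}}

Let $k\le n<p$. Write $P=\sum_{t<k}a_t\binom Xt$ with $0\le a_t<p$, and put $\alpha_t=a_t/p$. Then $P(i)\in S$ exactly when $\lfloor2\sum_t\alpha_t\binom it\rfloor$ is even.

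Let $Y_i$ be the indicator of this event. The pattern $(Y_0,\ldots,Y_n)$ is determined by the position of $\alpha\in[0,1)^k$ relative to $H\le2k(n+1)n^k$ hyperplanes. There are thus at most $(2H+1)^k=\exp(O(k^2\log n))$ patterns. Take $k=d+1$. If $\{1,\ldots,n\}$ is shattered, then $n\ll d^2\log n$, and so $n\ll d^2\log d$. An affine change of variable gives the same bound for every progression.

For uniform $P$ the sequence $(Y_i)$ is stationary. Its Shannon entropy $\mathbf H$ therefore satisfies
$$\mathbf H(Y_0\mid Y_1,\ldots,Y_n)\le\frac{\mathbf H(Y_0,\ldots,Y_n)}{n+1}\ll\frac{k^2\log n}n .$$
Hence some function of $Y_1,\ldots,Y_n$ predicts whether $P(0)\in S$, with error probability $O(k^2\log n/n)$. By averaging, there are a secret in $S$ and a secret in $S^c$ for each of which the error probability is still $O(k^2\log n/n)$. These two secrets have the required property. \qed

\begin{thebibliography}{99}

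\bibitem{AKMS} R. Ahlswede, L. H. Khachatrian, C. Mauduit and A. S\'ark\"ozy, A complexity measure for families of binary sequences, \emph{Period. Math. Hungar.} 46 (2003), 107--118.

\bibitem{ABR} J. C. Andrade, L. Bary-Soroker and Z. Rudnick, Shifted convolution and the Titchmarsh divisor problem over $\F_q[t]$, \emph{Phil. Trans. R. Soc. A} 373 (2015); arXiv:1407.2076.

\bibitem{BDM} R. Balasubramanian, C. Dartyge and \'E. Mosaki, Sur la complexit\'e de familles d'ensembles pseudo-al\'eatoires, arXiv:1302.4622.

\bibitem{BDIR} F. Benhamouda, A. Degwekar, Y. Ishai and T. Rabin, On the local leakage resilience of linear secret sharing schemes, \emph{J. Cryptology} 34 (2021).

\bibitem{BEK} P. Borwein, T. Erd\'elyi and G. K\'os, Littlewood-type problems on $[0,1]$, \emph{Proc. London Math. Soc.} 79 (1999), 22--46.

\bibitem{DMS} C. Dartyge, \'E. Mosaki and A. S\'ark\"ozy, On large families of subsets of the set of the integers not exceeding $N$, \emph{Ramanujan J.} 18 (2009), 209--229.

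\bibitem{GT} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012), 1231--1372.

\bibitem{DQI} S. P. Jordan et al., Optimization by decoded quantum interferometry, arXiv:2408.08292.

\bibitem{KK} O. Klein and I. Komargodski, New bounds on the local leakage resilience of Shamir's secret sharing scheme, \emph{CRYPTO 2023}.

\bibitem{Ng} H. H. Nguyen, Local leakage resilience of Shamir secret sharing: below half threshold rate, arXiv:2610.17711.

\bibitem{NS} J. B. Nielsen and M. Simkin, Lower bounds for leakage-resilient secret sharing, \emph{EUROCRYPT 2020}.

\bibitem{SW1} Y. Sun and M. Wootters, On worst-case optimal polynomial intersection, arXiv:2604.09533.

\bibitem{SW2} Y. Sun and M. Wootters, Improved local leakage resilience of Shamir secret sharing and worst-case optimal polynomial intersection, arXiv:2610.12357.

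\bibitem{Sz} B. Szegedy, On higher order Fourier analysis, arXiv:1203.2260.

\bibitem{Wo} T. D. Wooley, Vinogradov's mean value theorem via efficient congruencing, \emph{Ann. of Math.} 175 (2012), 1575--1627.

\bibitem{ZWK} C. Zhang, X. Wang and X. Kong, Shamir's secret sharing is locally leakage resilient at any positive reconstruction rate, arXiv:2612.37095.

\end{thebibliography}

\end{document}
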